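\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Sc}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The current and the tagged particle in reversible lattice gases]{Invariance principle and MDP for the current and the tagged particle in reversible single-file lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

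\begin{document}

\begin{abstract}
We prove that the current and the tagged particle converge to fractional Brownian motion with Hurst index $1/4$ in every reversible finite-range lattice gas on $\Z$ started from a spatially mixing equilibrium. No gradient condition, irreducibility or spectral gap is assumed. For Kawasaki dynamics at any positive temperature, we also prove sample path moderate deviation principles (MDP) on all moderate scales. These results extend those of \cite{PS} and \cite{XZ2} for the simple exclusion process.
\end{abstract}

\maketitle

\section{Introduction}

A single-file system consists of particles on a line which never overtake each other. A particle can then travel far only if many others do the same, and its motion is slower than diffusive. Describing this motion for a general interaction is an old problem, for which we refer to \cite[Part II, Section 6.4]{Spohn}.

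The best understood lattice example is the symmetric simple exclusion process (SSEP), in which neighboring sites of $\Z$ exchange their contents at rate $1/2$. Let it start from the Bernoulli measure of density $\rho$. Write $J(t)$ for the current through a fixed bond and $X(t)$ for the position of a tagged particle. Both have Gaussian fluctuations of order $t^{1/4}$ \cite{Arratia,RV,DF}. Peligrad and Sethuraman \cite{PS} proved that
\[
\big\{N^{-1/2}X(tN^2):0\le t\le T\big\}\Rightarrow\big\{\sigma_XB^{1/4}_t:0\le t\le T\big\},
\]
where $B^{1/4}$ is the fractional Brownian motion with Hurst index $1/4$, and likewise for $J$. This confirmed, for the SSEP, a conjecture of Spohn \cite[Conjecture 6.5]{Spohn}. Xue and Zhao \cite{XZ2} obtained the matching sample path MDP on the scales $\sqrt{N\log N}\ll a_N\ll N$.

The same limit is expected whatever the interaction. When the number of particles is the only conserved quantity, fluctuating hydrodynamics predicts \cite{Kollmann,KMS}
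\begin{equation}\label{kollmann}
\sigma_X^2=\frac{2}{\rho^2}\sqrt{\frac{\chi\sigma}{\pi}},
\end{equation}
where $\chi$ is the compressibility and $\sigma$ the Green--Kubo conductivity. The proofs in \cite{PS,XZ2} rely on the stirring construction, which is special to the SSEP. A generic model is moreover of non-gradient type. The existing theory of such models rests on a diffusive spectral gap and on knowing all conservation laws. Neither is available in general when the jumps are subject to constraints, or when the file contains several species.

The purpose of this paper is to prove the fractional Brownian limit for all reversible finite-range lattice gases on $\Z$, under a spatial mixing condition on the equilibrium measure alone. The rates may vanish, and there may be infinitely many conservation laws. The variance involves the square root of a diffusion operator acting on the space of conserved quantities, and \eqref{kollmann} is in general only an upper bound. See Theorem \ref{thm:IP}. For Kawasaki dynamics with positive rates and any finite-range interaction, Theorem \ref{thm:MDP} gives \eqref{kollmann} together with the sample path MDP in the whole range $\sqrt N\ll a_N\ll N$.

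The overall plan is that of \cite{XZ2}. The current is an increment of the density field tested against a long ramp, plus a space average of currents; this decomposition goes back to \cite{RV,JL1}. The average is shown to be small, the covariance of $B^{1/4}$ is identified in Fourier variables, and estimates uniform in time lead to sample paths and to the tagged particle. In \cite{XZ2} the behavior of the density field was supplied by \cite{GQ}. Here it has to be proved, and this is the main work. Our observation is that the generator of a local move commutes with conditioning on a half-line, unless the move takes place at the endpoint. We apply this conditioning to the Euler--Lagrange equation of the Green--Kubo problem. The result is an exact identity which turns the optimal flux into a gradient (Lemma \ref{lem:key}). It replaces the characterization of closed forms in the non-gradient method, and it needs no spectral gap.

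Two questions are left open. We do not know which models with vanishing rates satisfy the MDP. Also, when $\sigma=0$ our limit is the zero process, and we do not identify the true order of the fluctuations.

\subsection{Related literature}
The exponent $1/4$ was found by Harris \cite{Harris} for colliding Brownian particles. For the SSEP, central limit theorems are known out of equilibrium \cite{JL1}, with bond disorder \cite{JL2} and with particle-dependent rates \cite{GJ}. Large deviations were proved in \cite{SV} and fixed-time moderate deviations in \cite{XZ1}. Moderate deviations have since been obtained for the weakly asymmetric exclusion process \cite{XZ3} and for the density field of the facilitated exclusion process \cite{Zhao}. Both are gradient models, and we are not aware of an earlier MDP for the current in a non-gradient one.

The non-gradient method is due to Varadhan \cite{Varadhan} and Quastel \cite{Quastel}. See \cite{VY} for Gibbs measures, \cite{BS} for a general formulation under a spectral gap assumption, and \cite{FGW} for a quantitative alternative. Equilibrium density fluctuations of non-gradient models with product invariant measures were obtained in \cite{Lu,Chang,Funaki}. For those models, the finite-dimensional limit of the current can be deduced by the argument of \cite{RV}. The recent papers \cite{GYZ,GZ} treat additive functionals and quadratic fields for non-degenerate rates and Bernoulli measures. The Hilbert space view of conserved quantities comes from \cite{BR,Spohn}.

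\subsection{Notation}
A function on the configuration space is \emph{local} if it depends on finitely many sites. We write $\tau_xf(\eta)=f(\eta(\cdot+x))$ and $\tau=\tau_1$, and call $h-\tau h$ a \emph{coboundary}. Given the equilibrium measure $\mu$, we put $\bar f=f-\mu(f)$. The inner product and norm of $L^2(\mu)$ and of $L^2(\R;L^2(\mu))$ are denoted by $\ip\cdot\cdot$ and $\|\cdot\|$. For a function $\varphi$ on $\R$, we abbreviate $\varphi_x=\varphi(x/N)$. Positive constants $C,c$ may change from line to line and never depend on $N$.

\subsection{Outline of the paper}
Section \ref{sec:results} contains the model and the two theorems. Section \ref{sec:prelim} collects martingale estimates in space and in time. In Section \ref{sec:variation}, we derive a linear equation for the conserved fields from the variational formula. Section \ref{sec:tight} deals with tightness, and Section \ref{sec:proofs} completes the proofs. The computations specific to Kawasaki dynamics are deferred to Appendix \ref{sec:calc}.

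\section{Model and results}\label{sec:results}

\subsection{Model}
Let $S$ be a finite set of local states and $\Omega=S^\Z$. A site in state $s$ holds $n(s)\in\{0,\ldots,n_*\}$ particles, and we write $n_x(\eta)=n(\eta(x))$. Fix $r\ge1$ and rates $\mathsf c(w,w')\ge0$ for $w,w'\in S^{r+1}$, which vanish unless the words $w$ and $w'$ hold the same number of particles. The process $\{\eta_t\}_{t\ge0}$ has generator
\[
L=\sum_{b\in\Z}L_b,\qquad L_bf(\eta)=\sum_{w'}\mathsf c\big(\eta|_{[b,b+r]},w'\big)\big\{f(\eta^{b,w'})-f(\eta)\big\},
\]
where $\eta^{b,w'}$ is obtained by writing $w'$ in the window $[b,b+r]$. We call this transition a \emph{move in window $b$}. Local functions form a core for $L$ \cite[Chapter I]{Liggett}.

The initial law is a probability measure $\mu$ on $\Omega$, and $\P,\E$ refer to the resulting process. Let $P_x$ be the conditional expectation under $\mu$ given $\{\eta(y):y\le x\}$. Our assumptions are the following.
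\begin{itemize}
\item[(A1)] The measure $\mu$ is invariant and ergodic under translations, and each $L_b$ is symmetric in $L^2(\mu)$.
\item[(A2)] The density $\rho=\mu(n_0)$ is positive, and $\sum_{y\ge0}\|P_0\bar n_y\|_\infty<\infty$.
\end{itemize}
The sum in (A2) is finite for every irreducible aperiodic Markov chain of finite order.

We speak of \emph{Kawasaki dynamics} in the following special case. The state space is $S=\{0,1\}$ with $n(s)=s$. The measure $\mu$ is the Gibbs measure of a Hamiltonian $H=\sum_x\tau_xU$, where $U$ is any real local function; the temperature and the chemical potential are included in $U$. The only move in a window exchanges two fixed neighboring sites of the window, and its rate is positive whenever their states differ.

Other examples are kinetically constrained gases, the symmetric facilitated exclusion process in its active phase, and mixtures of species which cannot overtake each other. In the last example the whole order of the species is conserved.

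The current $J_x(t)$ is the net number of particles that have crossed from $x-1$ to $x$ by time $t$. Thus each move adds to $J_x$ the change it produces in $\sum_{y\ge x}n_y$. Put $J=J_0$. We label the particles from left to right, keep the labels ordered, and tag the first particle in $[0,\infty)$ at time zero. Its position is
\begin{equation}\label{Xdef}
X(t)=\max\{x:\Sigma_t(x)\le J(t)\},
\end{equation}
where $\Sigma_t(0)=0$ and $\Sigma_t(x+1)-\Sigma_t(x)=n_x(\eta_t)$ for all $x\in\Z$.

\subsection{Invariance principle}
Let $\Delta_x=P_x-P_{x-1}$, and let $\Hc\subset L^2(\mu)$ be the range of $\Delta_0$. An element $q\in\Hc$ represents the extensive quantity $\sum_x\tau_xq$. The \emph{conserved quantities} form the closed subspace
\[
\Qc=\Big\{q\in\Hc:\ L_0\sum_{x=0}^k\tau_xq=0\ \text{ for all }k\ge r\Big\}.
\]
The number of particles is represented by $m=\sum_{y\ge0}\Delta_0n_y$. We shall see that $m\in\Qc$ and $\|m\|^2=\chi:=\sum_x\mathrm{Cov}(n_0,n_x)$.

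Put $\Ec_0(f)=-\ip f{L_0f}$. The \emph{diffusion operator} is the bounded nonnegative self-adjoint operator $D$ on $\Qc$ with
\begin{equation}\label{Ddef}
\ip q{Dq}=\inf_{g\ \mathrm{local}}\Ec_0\Big(\sum_{x=0}^rx\,\tau_xq+\sum_x\tau_xg\Big).
\end{equation}
The last sum runs over the finitely many terms that depend on the window $[0,r]$. The Green--Kubo conductivity is
\[
\sigma=\inf_{g\ \mathrm{local}}\Ec_0\Big(\sum_{x=0}^rx\,n_x+\sum_x\tau_xg\Big).
\]
Fix $T>0$, and normalize $B^{1/4}$ to have covariance $a(t,s)=\frac12(\sqrt t+\sqrt s-\sqrt{|t-s|})$.

\begin{theorem}\label{thm:IP}
Assume (A1) and (A2), and let
\[
\sigma_J^2=\frac2{\sqrt\pi}\ip m{\sqrt D\,m},\qquad \sigma_X=\frac{\sigma_J}\rho.
\]
Then, as $N\to\infty$,
\[
\big\{N^{-1/2}\big(J(tN^2),X(tN^2)\big):0\le t\le T\big\}\Rightarrow\big\{(\sigma_JB^{1/4}_t,\sigma_XB^{1/4}_t):0\le t\le T\big\}
\]
in the Skorohod space $\mathcal D([0,T],\R^2)$. For each fixed $t$, all moments converge as well.
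\end{theorem}

\begin{remark}
By Lemma \ref{lem:Q}, $\ip m{Dm}=\sigma$. Hence $\sigma_J>0$ if and only if $\sigma>0$. The Cauchy--Schwarz inequality gives $\sigma_J^2\le2\sqrt{\chi\sigma/\pi}$, so \eqref{kollmann} holds exactly when $Dm$ is a multiple of $m$. The inequality is strict, for instance, for the total current of two independent SSEPs with different rates. The case $\sigma=0$ occurs when the moves conserve the center of mass.
\end{remark}

\subsection{MDP for Kawasaki dynamics}
For a continuous function $f$ on $[0,T]$, let
\[
I(f)=\sup\Big\{\sum_k\beta_kf(t_k)-\frac12\sum_{k,l}\beta_k\beta_l\,a(t_k,t_l)\Big\},
\]
where the supremum is over finite families of $t_k\in[0,T]$ and $\beta_k\in\R$. Put $I(f)=+\infty$ if $f$ is discontinuous. This is half the squared Cameron--Martin norm of $B^{1/4}$.

\begin{theorem}\label{thm:MDP}
For Kawasaki dynamics, $\sigma_J^2=2\sqrt{\chi\sigma/\pi}>0$. Suppose that $a_N/\sqrt N\to\infty$ and $a_N/N\to0$, and let $J^N=\{J(tN^2)/a_N:0\le t\le T\}$. Then, for every closed set $\mathcal C$ and every open set $\mathcal O$ in $\mathcal D([0,T],\R)$,
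\[
\limsup_{N\to\infty}\frac N{a_N^2}\log\P(J^N\in\mathcal C)\le-\inf_{\mathcal C}\frac I{\sigma_J^2},\qquad
\liminf_{N\to\infty}\frac N{a_N^2}\log\P(J^N\in\mathcal O)\ge-\inf_{\mathcal O}\frac I{\sigma_J^2}.
\]
The same bounds hold for $\{X(tN^2)/a_N:0\le t\le T\}$, with $\sigma_X$ in place of $\sigma_J$.
\end{theorem}

\section{Preliminary estimates}\label{sec:prelim}

\subsection{Martingales in space}
Each $-L_b$ is a bounded nonnegative self-adjoint operator on $L^2(\mu)$. Put
\[
A_b=(-L_b)^{1/2},\qquad\Ec(F)=\sum_b\|A_bF\|^2.
\]
The operators $A_b$ and $L_b$ have the same kernel, and $\tau_xA_b=A_{b+x}\tau_x$. Now $L_b$ annihilates the range of $P_x$ if $x<b$, and maps it into itself if $x\ge b+r$. By self-adjointness,
\begin{equation}\label{commute}
A_bP_x=P_xA_b=0\quad(x<b),\qquad A_bP_x=P_xA_b\quad(x\ge b+r).
\end{equation}
Let $R_k$ be the conditional expectation given the sites in $[-k,k]$. For the same reason, $R_k$ commutes with $A_b$ if the window $b$ is contained in $[-k,k]$ or is disjoint from it. In the second case the product is zero.

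Call $F\in L^2(\mu)$ \emph{finitary} if $A_bF=0$ for all but finitely many $b$. For such $F$,
\begin{equation}\label{localize}
\lim_{k\to\infty}\sum_b\|A_b(R_kF-F)\|=0.
\end{equation}
Indeed, a term vanishes unless $A_bF\ne0$ or the window straddles an end of $[-k,k]$, and every term is at most $C\|R_kF-F\|$. Define
\[
\nabla F=\sum_b\tau_{-b}A_bF=\sum_xA_0\tau_xF,
\]
and let $\Gc$ be the closure in $L^2(\mu)$ of $\{\nabla g:g\text{ local}\}$. By \eqref{localize}, $\nabla F\in\Gc$ for every finitary $F$.

If $q\in\Qc$, then by definition and by \eqref{commute},
\begin{equation}\label{conserved}
A_0\tau_xq=0\quad(x\notin[0,r]),\qquad\sum_{x=0}^rA_0\tau_xq=0.
\end{equation}
Define the bounded operator $B:\Qc\to L^2(\mu)$ by $Bq=\sum_{x=0}^rxA_0\tau_xq$. Let $j(q)$ be the orthogonal projection of $Bq$ on $\Gc^\perp$. Then \eqref{Ddef} reads
\begin{equation}\label{Dj}
\ip q{Dq}=\|j(q)\|^2,\qquad Dq=B^*j(q).
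\end{equation}

We next recall Gordin's decomposition \cite{Gordin}. Put $\kappa(v)=\sum_{y\in\Z}\Delta_0\tau_yv\in\Hc$. In each of the following cases the series converges, and $\bar v-\kappa(v)=\gamma-\tau\gamma$ for some $\gamma$.
\begin{itemize}
\item[(a)] The function $v$ is a finite sum of its components $\Delta_yv$. Then $v-\kappa(v)=\sum_y(\Delta_yv-\tau_{-y}\Delta_yv)$, and $\gamma\in L^2(\mu)$.
\item[(b)] $v=n_0$. Then $\kappa(v)=m$ and $\gamma=\sum_{y\ge0}P_{-1}\tau_y\bar v$. Both are bounded by (A2). In particular $\|m\|^2=\chi$.
\item[(c)] The dynamics is Kawasaki and $v$ is local. After a translation $v=P_0v$, and the formula for $\gamma$ in (b) applies. Since $\mu$ is an exponentially mixing Markov chain of finite order, $\gamma$ and $\kappa(v)$ are local.
\end{itemize}

For a finite sum $\Phi(u)=\sum_i\varphi^i(u)v_i$, where $v_i\in L^2(\mu)$ and each $\varphi^i$ has compact support and bounded variation, define
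\[
Z_N(\Phi)=N^{-1/2}\sum_x\tau_x\Phi(x/N),\qquad Y_t(\Phi)=Z_N(\Phi)(\eta_{tN^2}).
\]
A summation by parts gives
\begin{equation}\label{gordin}
Z_N(\varphi\bar v)-Z_N(\varphi\kappa(v))=O(N^{-1/2}),
\end{equation}
in $L^2(\mu)$ in case (a), and in $L^\infty(\mu)$ in cases (b) and (c). If $\Phi$ takes values in $\Hc$, the terms of $Z_N(\Phi)$ are martingale differences, so $\|Z_N(\Phi)\|\to\|\Phi\|$. For bounded $e\in\Hc$, Azuma's inequality gives
\begin{equation}\label{azuma}
\log\mu\Big(\exp\sum_x\lambda_x\tau_xe\Big)\le\frac12\|e\|_\infty^2\sum_x\lambda_x^2.
\end{equation}

\begin{lemma}\label{lem:Q}
We have $m\in\Qc$ and $\ip m{Dm}=\sigma$. The orthogonal complement of $\Qc$ in $\Hc$ is the closure of $\{\kappa(L_0v):v\text{ local}\}$.
\end{lemma}

\begin{proof}
Write $m=\bar n_0+\tau\gamma-\gamma$ as in (b). By \eqref{commute}, $A_b\gamma=0$ if $b\ge0$ or $b+r\le-1$. Thus $A_0\tau_x\gamma=0$ unless $1\le x\le r$. Since moves conserve particles, for $k\ge r$,
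\[
A_0\sum_{x=0}^k\tau_xm=A_0\Big(\sum_{x=0}^kn_x+\tau_{k+1}\gamma-\gamma\Big)=0.
\]
Similarly, $Bm=A_0\sum_{x=0}^rxn_x-\nabla\gamma$. As $\nabla\gamma\in\Gc$, this gives $\ip m{Dm}=\sigma$.

Let $q\in\Hc$, $k\ge r$, and let $v=P_kv$ be local. By \eqref{commute}, $L_0v=\sum_{y=0}^k\Delta_yL_0v$. Therefore
\[
\ip q{\kappa(L_0v)}=\Big\langle L_0\sum_{y=0}^k\tau_yq,\,v\Big\rangle.
\]
The function $L_0\sum_{y=0}^k\tau_yq$ lies in the range of $P_k$. So these numbers vanish for all $k$ and $v$ exactly when $q\in\Qc$.
\end{proof}

\subsection{Two regimes}
We prove the two theorems together. Write $a_N=\theta_N\sqrt N$. For a sequence $\xi=(\xi_N)$ of random variables, we define a seminorm $\|\xi\|_*$ and a notion of being \emph{asymptotically Gaussian with variance $v$}.

\smallskip
\emph{Regime I.} The model satisfies (A1) and (A2), and $\theta_N=1$. We put $\|\xi\|_*^2=\limsup_N\E\xi_N^2$. Asymptotically Gaussian means convergence in law to $\mathcal N(0,v)$.

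\smallskip
\emph{Regime II.} The dynamics is Kawasaki, $\theta_N\to\infty$ and $\theta_N^2/N\to0$. We let $\|\xi\|_*$ be the least $s\ge0$ such that
\[
\limsup_{N\to\infty}\theta_N^{-2}\log\E e^{z\theta_N\xi_N}\le z^2s^2/2\qquad\text{for all }z\in\R.
\]
Asymptotically Gaussian means that, for all $z$, the limit exists and equals $z^2v/2$.

\smallskip
In both regimes the following closure property holds.
\begin{itemize}
\item[(C)] If $\xi^\eps$ is asymptotically Gaussian with variance $v_\eps$, and if $v_\eps\to v$ and $\|\xi-\xi^\eps\|_*\to0$ as $\eps\to0$, then $\xi$ is asymptotically Gaussian with variance $v$.
\end{itemize}
This is standard in regime I. In regime II, use H\"older's inequality
\[
\log\E e^{U+V}\le p^{-1}\log\E e^{pU}+p'^{-1}\log\E e^{p'V},
\]
which also gives the triangle inequality for $\|\cdot\|_*$. Apply it to $\xi=\xi^\eps+(\xi-\xi^\eps)$ and to $\xi^\eps=\xi+(\xi^\eps-\xi)$. Then let $N\to\infty$, $\eps\to0$ and $p\downarrow1$, in this order.

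\subsection{Martingales in time}
Let $G=(G_b(s))$ be a finite family of local functions depending boundedly on $s\in[0,T]$. If a move occurs in window $b$ at time $sN^2$, record the change it produces in $G_b(s)$. Let $\Sc(G)$ be the sum of these changes, and put
\[
\Ic(G)=N^2\int_0^T\sum_bL_bG_b(s)(\eta_{sN^2})\,ds,\qquad\Mc(G)=\Sc(G)-\Ic(G).
\]
Then $\Mc(G)$ is the final value of a martingale, and
\begin{equation}\label{isometry}
\E\Mc(G)^2=2N^2\int_0^T\sum_b\|A_bG_b(s)\|^2ds.
\end{equation}
If the changes recorded in window $b$ are bounded by $\delta_b\le C_0$, the exponential martingale gives
\begin{equation}\label{crude}
\log\E e^{\pm\Mc(G)}\le CTN^2\sum_b\delta_b^2,
\end{equation}
where $C$ depends only on $C_0$ and the rates.

We shall use the forward--backward decomposition of Lyons and Zheng \cite{LZ}. Suppose that the recorded changes are determined by the trajectory, as they always are for Kawasaki dynamics. Time reversal preserves the law of the process and the integral $\Ic$, and changes the sign of $\Sc$. Hence
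\begin{equation}\label{reversal}
2\Sc(G)=\Mc(G)-\Mc',\qquad2\Ic(G)=-\Mc(G)-\Mc',
\end{equation}
where $\Mc'$ has the law of $\Mc(G(T-\cdot))$. By the Cauchy--Schwarz inequality, \eqref{crude} then holds for $\Sc(G)$ and $\Ic(G)$ too.

For $\alpha$ bounded on $[0,T]$, $\psi\in C_c^\infty(\R)$ and $f$ local, let $G[\alpha,\psi,f]$ denote the family
\[
G_b(s)=N^{-3/2}\alpha(s)\psi_b\,\tau_bf.
\]

\begin{lemma}\label{lem:gauss}
Let $\Phi=\sum_i\varphi^ie_i$, where $\varphi^i\in C_c^\infty(\R)$ and the $e_i\in\Hc$ are bounded, and local in regime II. Then the finite sum
\[
\xi_N=Y_0(\Phi)+\sum_i\Mc(G[\alpha_i,\psi^i,f_i])
\]
is asymptotically Gaussian with variance
\[
v=\|\Phi\|^2+2\int_0^T\Big\|\sum_i\alpha_i(s)\psi^iA_0f_i\Big\|^2ds.
\]
\end{lemma}

\begin{proof}
Put $\lambda=z\theta_N$. Let $K\ge0$ be the sum of
\[
\sum_x\log P_{x-1}\exp\{\lambda N^{-1/2}\tau_x\Phi(x/N)\}(\eta_0)
\]
and the exponential compensator of the martingale $\lambda\sum_i\Mc(G[\alpha_i,\psi^i,f_i])$. Conditioning on $\eta_0$, and then integrating out the sites from right to left, we get $\E e^{\lambda\xi_N-K}=1$.

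Since $\lambda N^{-1/2}\to0$, Taylor's formula gives $K=\frac12\lambda^2(V_N+o(1))$ uniformly, where
\[
V_N=\frac1N\sum_x\tau_xP_{-1}\big[\Phi(x/N)^2\big](\eta_0)+\int_0^T\frac1N\sum_b\tau_b\Gamma\Big(\sum_i\alpha_i(s)\psi^i_bf_i\Big)(\eta_{sN^2})\,ds
\]
and $\Gamma(f)=L_0f^2-2fL_0f$. The variables $V_N$ are uniformly bounded. Using the same identity with $2\lambda$, we see that $\E e^{2\lambda\xi_N}\le e^{C\lambda^2}$.

Note that $\mu(\Gamma(f))=2\|A_0f\|^2$. Let $p_N=\P(|V_N-v|>\eps)$. In regime I, stationarity and the $L^1$ ergodic theorem for translations give $p_N\to0$. In regime II, \eqref{gordin}, \eqref{azuma} and Jensen's inequality in time give $p_N\le Ce^{-cN}$, with constants depending on $\eps$. In both cases,
\[
\E\big[e^{\lambda\xi_N};|V_N-v|>\eps\big]\le e^{C\lambda^2}p_N^{1/2}\to0.
\]
On the complementary event, $|K-\lambda^2v/2|\le\eps\lambda^2$ for large $N$. Therefore
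\[
(1-o(1))e^{\lambda^2(v/2-\eps)}\le\E e^{\lambda\xi_N}\le e^{\lambda^2(v/2+\eps)}+o(1).
\]
As $\eps$ is arbitrary, the lemma follows in both regimes.
\end{proof}

\section{Variational formula and the linear equation}\label{sec:variation}

The main result of this section says that the conserved fields solve a linear stochastic heat equation whose diffusion operator is given by \eqref{Ddef}.

\begin{proposition}\label{prop:eq}
Let $q\in\Qc$, $\varphi\in C_c^\infty(\R)$ and $t\le T$. Let $\alpha\in C^1([0,t])$, extended by zero to $[0,T]$. In either regime, for every $\eps>0$ there is a local function $f$ such that $\|A_0f-j(q)\|\le\eps$ and
\[
\Big\|\alpha(t)Y_t(\varphi q)-\alpha(0)Y_0(\varphi q)-\int_0^tY_s\big(\alpha'(s)\varphi q+\alpha(s)\varphi''Dq\big)ds-\Mc(G[\alpha,\varphi',f])\Big\|_*\le C\eps,
\]
where $C$ does not depend on $\eps$.
\end{proposition}

\subsection{The optimal flux as a gradient}
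For $V\in L^2(\mu)$, put
\[
\|V\|_{-1}^2=\sup_{F\ \mathrm{local}}\frac{\ip VF^2}{\|F\|^2+N^2\Ec(F)}=\ip V{(1-N^2L)^{-1}V}.
\]
We write $V_N\approx V_N'$ if $\|V_N-V_N'\|_{-1}\to0$. Clearly
\begin{equation}\label{dual}
\|V\|_{-1}\le\|V\|,\qquad\Big\|\sum_bA_bV_b\Big\|_{-1}^2\le N^{-2}\sum_b\|V_b\|^2.
\end{equation}
Since $\ip V{e^{sN^2L}V}\ge0$, we also have the Kipnis--Varadhan bound \cite{KV}
\begin{equation}\label{KV}
\E\Big(\int_0^t\alpha(s)V(\eta_{sN^2})ds\Big)^2\le2te^t\|\alpha\|_\infty^2\|V\|_{-1}^2.
\end{equation}
Let $\Pi$ be the orthogonal projection of $\Hc$ on $\Qc$. The first lemma is the Boltzmann--Gibbs principle.

\begin{lemma}\label{lem:BG}
For $e\in\Hc$ and $\varphi\in C_c^\infty(\R)$, we have $Z_N(\varphi e)\approx Z_N(\varphi\Pi e)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Q} and \eqref{gordin}, it suffices to show that $Z_N(\varphi L_0v)\approx0$ for local $v$. This function equals $-N^{-1/2}\sum_b\varphi_bA_b\tau_bA_0v$. Its norm $\|\cdot\|_{-1}$ is $O(1/N)$ by \eqref{dual}.
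\end{proof}

The second lemma is the central step of the paper. For $j\in L^2(\mu)$, put
\[
\Theta_N(\varphi,j)=N^{1/2}\sum_b\varphi_bA_b\tau_bj.
\]

\begin{lemma}\label{lem:key}
For $j\in\Gc^\perp$ and $\varphi\in C_c^\infty(\R)$, we have $\Theta_N(\varphi,j)\approx-Z_N(\varphi'B^*j)$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $F$ be local. By \eqref{commute}, $P_xF$ is finitary, so
\[
0=\ip j{\nabla P_xF}=\sum_b\ip{\tau_bj}{A_bP_xF}.
\]
The terms with $b>x$ vanish. In those with $b\le x-r$, the operators $A_b$ and $P_x$ commute. This yields the exact identity
\begin{equation}\label{identity}
\ip{\tau_xp}F=-\sum_{b\le x-r}\ip{\tau_bP_{x-b}j}{A_bF},\qquad p:=\sum_{-r<b\le0}P_0A_b\tau_bj.
\end{equation}

\emph{Step 2.} Multiply \eqref{identity} by $\varphi_{x+1}-\varphi_x$ and sum over $x$. Since $P_lj=j-\sum_{k>l}\Delta_kj$, we obtain
\begin{equation}\label{summed}
\Big\langle\sum_x(\varphi_{x+1}-\varphi_x)\tau_xp,\,F\Big\rangle=\sum_b\ip{\tau_b(\varphi_{b+r}j+e_b)}{A_bF},
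\end{equation}
where
\[
e_b=\sum_{k>r}(\varphi_{b+k}-\varphi_{b+r})\Delta_kj.
\]
The functions $\Delta_kj$ are orthogonal and $\sum_k\|\Delta_kj\|^2\le\|j\|^2$. By dominated convergence,
\[
\sum_b\|e_b\|^2\le CN\sum_{k>r}\min\{1,k^2/N^2\}\,\|\Delta_kj\|^2=o(N).
\]
Also $\sum_b(\varphi_{b+r}-\varphi_b)^2=O(1/N)$. After multiplication by $N^{1/2}$, the right-hand side of \eqref{summed} is therefore $\ip{\Theta_N(\varphi,j)}F+o(N)\Ec(F)^{1/2}$, uniformly in $F$. The left-hand side becomes $\ip{Z_N(\varphi'p)}F+O(N^{-1/2})\|F\|$. Hence
\[
\Theta_N(\varphi,j)\approx Z_N(\varphi'p).
\]

\emph{Step 3.} By \eqref{commute}, $p=\sum_{-r<y\le0}\Delta_yp$. So \eqref{gordin} and Lemma \ref{lem:BG} allow us to replace $p$ by $\Pi\kappa(p)$. For $q\in\Qc$, by \eqref{conserved},
\[
\ip q{\kappa(p)}=\sum_{-r<b,y\le0}\ip{A_b\tau_yq}{\tau_bj}=\sum_{x=0}^r(r-x)\ip{A_0\tau_xq}j=-\ip{Bq}j.
\]
Thus $\Pi\kappa(p)=-B^*j$, as required.
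\end{proof}

\subsection{Proof of Proposition \ref{prop:eq} in regime I}
Write $j=j(q)$. Choose a local $g$ with $\|Bq+\nabla g-j\|\le\eps$. Since $j$ lies in the closure of the range of $A_0$, we can also choose a local $f$ with $\|A_0f-j\|\le\eps$. Consider the corrected field
\begin{equation}\label{corrected}
F_N=Z_N(\varphi q)+N^{-1}Z_N(\varphi'g).
\end{equation}
Its second term is uniformly $O(N^{-1/2})$. By \eqref{conserved} and Taylor's formula,
\begin{equation}\label{gradF}
A_bF_N=N^{-3/2}\varphi'_b\,\tau_b(Bq+\nabla g)+O(N^{-5/2})\quad\text{in }L^2(\mu),
\end{equation}
and only $O(N)$ values of $b$ contribute. Now $LF_N=-\sum_bA_bA_bF_N$, so \eqref{dual} gives
\[
\limsup_N\|N^2LF_N+\Theta_N(\varphi',j)\|_{-1}\le C\eps.
\]
By Lemma \ref{lem:key} and \eqref{Dj},
\begin{equation}\label{drift}
\limsup_N\|N^2LF_N-Z_N(\varphi''Dq)\|_{-1}\le C\eps.
\end{equation}
It also follows from \eqref{gradF} that
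\begin{equation}\label{noise}
\limsup_NN^2\sum_b\big\|A_b\big(F_N-N^{-3/2}\varphi'_b\tau_bf\big)\big\|^2\le C\eps^2.
\end{equation}

By \eqref{localize}, we may replace $F_N$ by the local function $R_kF_N$, with $k=k(N)$ so large that \eqref{drift}, \eqref{noise} and $\|F_N-Z_N(\varphi q)\|\to0$ still hold. Let $\alpha F_N$ denote the family $G_b(s)=\alpha(s)F_N$. Then
\begin{multline}\label{dynkin}
\alpha(t)F_N(\eta_{tN^2})-\alpha(0)F_N(\eta_0)-\int_0^t\alpha'(s)F_N(\eta_{sN^2})ds\\
=\Sc(\alpha F_N)=\Ic(\alpha F_N)+\Mc(\alpha F_N).
\end{multline}
We apply \eqref{KV} and \eqref{drift} to $\Ic(\alpha F_N)$, and \eqref{isometry} and \eqref{noise} to $\Mc(\alpha F_N)$. This proves the proposition in regime I. \qed

\subsection{Proof of Proposition \ref{prop:eq} in regime II}
Exponential estimates require a version of Lemma \ref{lem:key} with local functions. It is proved in Appendix \ref{sec:calc}.

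\begin{lemma}\label{lem:kawasaki}
For Kawasaki dynamics, the following hold.
\begin{enumerate}
\item $\Qc=\R m$, $\chi>0$ and $\sigma>0$. In particular $D=\sigma/\chi$.
\item For every $\eps>0$, there are local functions $f$ and $h$ such that
\[
L_0f=h-\tau h,\qquad\|A_0f-j(m)\|\le\eps,\qquad\|\Pi\kappa(h)-Dm\|\le\eps.
\]
\end{enumerate}
\end{lemma}

By part (1), we may take $q=m$, which is local. Choose $f,h$ as in part (2), and $g,F_N$ as in \eqref{corrected}. In view of \eqref{dynkin}, we have to study $\Sc(\alpha F_N)$.

Let $f_g$ be the local function inside $\Ec_0$ in \eqref{Ddef}, so that $A_0f_g=Bm+\nabla g$. Since $\mu$ has full support, the computation behind \eqref{gradF} holds for each move. That is, a move in window $b$ changes $F_N-N^{-3/2}\varphi'_b\tau_bf_g$ by $O(N^{-5/2})$, and only $O(N)$ windows contribute. By \eqref{crude} and \eqref{reversal},
\[
\|\Sc(\alpha F_N)-\Sc(G[\alpha,\varphi',f_g])\|_*=0.
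\]
As $\|A_0(f_g-f)\|\le2\eps$, Lemma \ref{lem:gauss} and \eqref{reversal} give
\[
\|\Sc(G[\alpha,\varphi',f_g-f])\|_*\le C\eps.
\]
We are left with $\Mc(G[\alpha,\varphi',f])+\Ic(G[\alpha,\varphi',f])$. Since $L_0f=h-\tau h$, a summation by parts and \eqref{gordin} show that, uniformly,
\[
\Ic(G[\alpha,\varphi',f])=\int_0^t\alpha(s)Y_s(\varphi''\kappa(h))\,ds+O(N^{-1/2}).
\]

By Lemma \ref{lem:Q}, there is a local $v$ such that
\[
\kappa(h)=Dm+\kappa(L_0v)+e,\qquad\|e\|\le2\eps,
\]
where $e\in\Hc$ is local. The term $Dm$ produces the integral in the proposition. Up to $O(N^{-1/2})$, the term $\kappa(L_0v)$ contributes $N^{-1}\Ic(G[\alpha,\varphi'',v])$, whose seminorm is zero by \eqref{crude} and \eqref{reversal}. Finally, Jensen's inequality and stationarity give
\[
\E\exp\Big\{\lambda\int_0^t\alpha(s)Y_s(\varphi''e)ds\Big\}\le\max_\pm\E\exp\big\{\pm\lambda t\|\alpha\|_\infty Y_0(\varphi''e)\big\}.
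\]
By Lemma \ref{lem:gauss}, the contribution of $e$ thus has seminorm at most $C\eps$. \qed

\section{Exponential tightness}\label{sec:tight}

The estimates of this section use only (A1) and (A2). They give tightness in regime I and exponential tightness in regime II.

\subsection{The space average of the current}
Conservation of particles reads $n_x(\eta_t)-n_x(\eta_0)=J_x(t)-J_{x+1}(t)$. Hence, for every integer $\ell\ge1$,
\begin{equation}\label{ramp}
J(t)=U_\ell(\eta_t)-U_\ell(\eta_0)+\hat J_\ell(t),
\end{equation}
where
\[
U_\ell=\sum_{x=0}^\ell\Big(1-\frac x\ell\Big)\bar n_x,\qquad\hat J_\ell=\frac1\ell\sum_{x=1}^\ell J_x.
\]

\begin{lemma}\label{lem:average}
For $t\ge0$ and $|\lambda|\le\ell$, we have $\log\E e^{\lambda\hat J_\ell(t)}\le C\lambda^2t/\ell$. In particular, $\E\hat J_\ell(t)^2\le Ct/\ell$.
\end{lemma}

\begin{proof}
Take $N=1$ and $T=t$. Then $\lambda\hat J_\ell(t)=\Sc(G)$ for
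\[
G_b=\frac\lambda\ell\sum_{y=b}^{b+r}\min\{y^+,\ell\}\,n_y,\qquad-r<b<\ell.
\]
Each recorded change is determined by the trajectory. By conservation of particles, it is at most $C|\lambda|/\ell$. Apply \eqref{crude} and \eqref{reversal}. The second moment bound follows by letting $\lambda\to0$.
\end{proof}

\subsection{Exponential tightness of the current}
The oscillation of $J_x$ over a time interval of length one is at most a constant times a Poisson variable with bounded mean. Thus, for all $x$ and $k$,
\begin{equation}\label{poisson}
\P\Big(\sup_{k\le s\le k+1}|J_x(s)-J_x(k)|>z\Big)\le Ce^{-z}.
\end{equation}

\begin{lemma}\label{lem:tail}
For $t\ge1$ and $z>0$,
\[
\P\Big(\sup_{s\le t}|J(s)|>z\Big)\le Ce^{-cz^2/\sqrt t}+Cte^{-cz}.
\]
\end{lemma}

\begin{proof}
Use \eqref{ramp} with $\ell=\max\{\lceil\sqrt t\rceil,\lfloor z/(4n_*)\rfloor\}$. If $\ell=\lceil\sqrt t\rceil$, then decomposition (b) and \eqref{azuma} give $\mu(|U_\ell|>z/4)\le Ce^{-cz^2/\sqrt t}$. Otherwise $|U_\ell|\le n_*\ell\le z/4$. In both cases $\ell\ge\sqrt t$ and $\ell\ge cz$, so Lemma \ref{lem:average} gives
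\[
\P(|\hat J_\ell(t)|>z/2)\le2\exp\big\{-c\min(z^2\ell/t,z\ell)\big\}\le2e^{-cz^2/\sqrt t}.
\]
Therefore $\P(|J(t)|>z)\le Ce^{-cz^2/\sqrt t}$ for all $t\ge1$ and $z>0$.

The increments of $J$ are stationary. So the process $J(k)$, indexed by integers, has sub-Gaussian increments for the metric $C|k-l|^{1/4}$. The entropy integral of $[0,t]$ in this metric is at most $Ct^{1/4}$, and Dudley's chaining bound yields
\[
\P\Big(\max_{k\le t}|J(k)|>z\Big)\le Ce^{-cz^2/\sqrt t}.
\]
Non-integer times are covered by \eqref{poisson}.
\end{proof}

Dividing $[0,T]$ into intervals of length $\delta$, we deduce that for large $N$,
\begin{equation}\label{modulus}
\P\Big(\sup_{\substack{s,t\le T\\|t-s|\le\delta}}|J(tN^2)-J(sN^2)|>\eps a_N\Big)\le\frac C\delta\Big(e^{-c\eps^2\theta_N^2/\sqrt\delta}+N^2e^{-c\eps a_N}\Big).
\end{equation}
In both regimes $a_N/(\theta_N^2+\log N)\to\infty$, so the last term is negligible.

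\subsection{Comparison with the tagged particle}

\begin{lemma}\label{lem:tagged}
For $0<\eps<\rho/2$ and $t,z\ge1$, with probability at least $1-C_\eps te^{-c_\eps z}$,
\[
|\rho X(s)-J(s)|\le2\big(n_*+\eps z+\eps|J(s)|/\rho\big)\qquad\text{for all }s\le t.
\]
\end{lemma}

\begin{proof}
For an integer time $k$, decomposition (b) and \eqref{azuma} give
\[
\P\big(|\Sigma_k(x)-\rho x|>\eps(|x|+z)/2\big)\le C_\eps e^{-c_\eps(|x|+z)}.
\]
The difference $\Sigma_s(x)-\Sigma_k(x)$ is the increment of $J_0-J_x$ over $[k,s]$, which is controlled by \eqref{poisson}. Sum these bounds over $k\le t$ and $x\in\Z$. With the stated probability, we get $|\Sigma_s(x)-\rho x|\le\eps(|x|+z)$ for all $s\le t$ and all $x$.

By \eqref{Xdef}, $|\Sigma_s(X(s))-J(s)|\le n_*$. Hence $|\rho X(s)-J(s)|\le n_*+\eps(|X(s)|+z)$. It remains to insert $\rho|X(s)|\le|\rho X(s)-J(s)|+|J(s)|$.
\end{proof}

Take $z=a_N$ and $t=TN^2$, apply Lemma \ref{lem:tail}, and let $N\to\infty$ and then $\eps\to0$. In both regimes this gives, for every $\delta>0$,
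\begin{equation}\label{equivalent}
\lim_{N\to\infty}\theta_N^{-2}\log\P\Big(\sup_{s\le TN^2}|\rho X(s)-J(s)|>\delta a_N\Big)=-\infty.
\end{equation}

\section{Proof of Theorems \ref{thm:IP} and \ref{thm:MDP}}\label{sec:proofs}

We begin with two finite-dimensional statements, valid in both regimes. Let $T_t=\exp(tD\partial_u^2)$ be the semigroup on $L^2(\R;\Qc)$ with Fourier multiplier $e^{-t\xi^2D}$. Fix finitely many $t_k\in[0,T]$ and $\beta_k\in\R$.

\begin{lemma}\label{lem:fields}
Let $\Phi$ be a finite sum of terms $\varphi q$, with $\varphi\in C_c^\infty(\R)$ and $q\in\Qc$. Then $\sum_k\beta_kY_{t_k}(\Phi)$ is asymptotically Gaussian with variance
\[
\sum_{k,l}\beta_k\beta_l\ip\Phi{T_{|t_k-t_l|}\Phi}.
\]
\end{lemma}

\begin{lemma}\label{lem:fdd}
The sequence $N^{-1/2}\sum_k\beta_kJ(t_kN^2)$ is asymptotically Gaussian with variance
\[
\sigma_J^2\sum_{k,l}\beta_k\beta_l\,a(t_k,t_l).
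\]
\end{lemma}

We first deduce the theorems, and prove the two lemmas afterwards.

\begin{proof}[Proof of Theorems \ref{thm:IP} and \ref{thm:MDP}]
In regime I, Lemma \ref{lem:fdd} gives the finite-dimensional limits of the current, and \eqref{modulus} gives tightness. The joint convergence with $X$ follows from \eqref{equivalent}. By Lemmas \ref{lem:tail} and \ref{lem:tagged}, all moments of $N^{-1/2}J(tN^2)$ and $N^{-1/2}X(tN^2)$ are bounded in $N$, so they converge. This proves Theorem \ref{thm:IP}.

In regime II, the value of $\sigma_J$ follows from Lemma \ref{lem:kawasaki}(1). By Lemma \ref{lem:fdd} and the G\"artner--Ellis theorem, the vector $(J^N(t_k))_k$ satisfies a large deviation principle with speed $\theta_N^2=a_N^2/N$. Its rate function is the Legendre transform of $\frac12\sigma_J^2\sum\beta_k\beta_la(t_k,t_l)$.

Interpolate $J$ linearly between integer times. After rescaling, the interpolation is exponentially equivalent to $J^N$ in the uniform norm by \eqref{poisson}. It is exponentially tight in $C([0,T])$ by \eqref{modulus} and the Arzel\`a--Ascoli theorem. The Dawson--G\"artner theorem and the inverse contraction principle \cite[Theorems 4.6.1 and 4.2.4]{DZ} give its large deviation principle in $C([0,T])$, with the good rate function $I/\sigma_J^2$. Exponential equivalence \cite[Theorem 4.2.13]{DZ} transfers the principle to $J^N$ and, by \eqref{equivalent}, to $\rho X(\cdot N^2)/a_N$. Since $I$ is quadratic, Theorem \ref{thm:MDP} follows.
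\end{proof}

\subsection{Proof of Lemma \ref{lem:fields}}
Fix one of the times $t=t_k$, and let $\eps>0$. Since $D$ is bounded, the function $s\mapsto T_{t-s}\Phi$ belongs to $C^1([0,t];H^2(\R;\Qc))$. It is annihilated by $\partial_s+D\partial_u^2$. Approximate it in this space, within $\eps$, by a finite sum
\[
\Psi_s=\sum_i\alpha_i(s)\varphi^iq_i,\qquad\alpha_i\in C^1([0,t]),\quad\varphi^i\in C_c^\infty(\R),\quad q_i\in\Qc.
\]
Then
\[
\|Y_t(\Phi-\Psi_t)\|_*+\Big\|\int_0^tY_s\big((\partial_s+D\partial_u^2)\Psi_s\big)ds\Big\|_*\le C\eps.
\]
In regime I, this follows from stationarity and the orthogonality of martingale differences. In regime II, we have $\Qc=\R m$, and we use \eqref{azuma} with Jensen's inequality in time.

Apply Proposition \ref{prop:eq} to each term of $\Psi$, with a sufficiently small error. We obtain local functions $f_i$, with $A_0f_i$ as close to $j(q_i)$ as we wish, such that
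\[
\Big\|Y_t(\Phi)-Y_0(\Psi_0)-\sum_i\Mc(G[\alpha_i,(\varphi^i)',f_i])\Big\|_*\le C\eps.
\]
In regime I, we further replace the $q_i$ in $Y_0(\Psi_0)$ by bounded elements of $\Hc$, which are dense.

Now multiply by $\beta_k$ and sum over $k$. By Lemma \ref{lem:gauss}, the approximating sequence is asymptotically Gaussian. By \eqref{Dj}, as the errors tend to zero its variance tends to
\[
\Big\|\sum_k\beta_kT_{t_k}\Phi\Big\|^2+2\int_0^T\Big\|\sqrt D\,\partial_u\sum_{k:\,t_k>s}\beta_kT_{t_k-s}\Phi\Big\|^2ds.
\]
For $s<t_k\wedge t_l$,
\[
2\ip{\partial_uT_{t_k-s}\Phi}{D\partial_uT_{t_l-s}\Phi}=\frac d{ds}\ip\Phi{T_{t_k+t_l-2s}\Phi}.
\]
Integrating this identity, we find the variance in the statement. Property (C) completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:fdd}}
For an integer $K\ge1$, let $g_K(u)=(1-u/K)^+\mathbf 1\{u\ge0\}$. By \eqref{ramp} with $\ell=KN$, \eqref{gordin} and Lemma \ref{lem:average},
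\begin{equation}\label{Japprox}
\big\|N^{-1/2}J(tN^2)-Y_t(g_Km)+Y_0(g_Km)\big\|_*\le C\sqrt{t/K}.
\end{equation}
For $\varphi\in C_c^\infty(\R)$, \eqref{azuma} gives $\|Y_t((g_K-\varphi)m)\|_*\le C\|g_K-\varphi\|_{L^2(\R)}$. By (C), Lemma \ref{lem:fields} therefore holds for $\Phi=g_Km$. Hence $\sum_k\beta_k\{Y_{t_k}(g_Km)-Y_0(g_Km)\}$ is asymptotically Gaussian with variance
\[
\frac12\sum_{k,l}\beta_k\beta_l\big\{v_K(t_k)+v_K(t_l)-v_K(|t_k-t_l|)\big\},\qquad v_K(t)=2\ip{g_Km}{(1-T_t)g_Km}.
\]

Let $\nu$ be the spectral measure of $D$ for the vector $m$, and let $\hat g_K(\xi)=\int e^{iu\xi}g_K(u)du$. By Parseval's identity,
\[
v_K(t)=\frac1\pi\iint|\hat g_K(\xi)|^2\big(1-e^{-t\lambda\xi^2}\big)\,d\xi\,\nu(d\lambda).
\]
The quantity $|\xi\hat g_K(\xi)|=|1-K^{-1}\int_0^Ke^{iu\xi}du|$ is at most $2$, and tends to $1$ for $\xi\ne0$. Dominated convergence gives
\[
\lim_{K\to\infty}v_K(t)=\frac1\pi\iint\frac{1-e^{-t\lambda\xi^2}}{\xi^2}\,d\xi\,\nu(d\lambda)=2\sqrt{\frac t\pi}\int\sqrt\lambda\,\nu(d\lambda)=\sigma_J^2\sqrt t.
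\]
The lemma follows from \eqref{Japprox} and (C). \qed

\appendix

\section{Calculations for Kawasaki dynamics}\label{sec:calc}

Here we prove Lemma \ref{lem:kawasaki}. The measure $\mu$ is a Markov chain of some finite order $r_0$ with positive transition probabilities, in either direction. We write $j=j(m)$.

\subsection{Proof that $\Qc=\R m$}
Let $q\in\Qc$. It depends only on the sites in $(-\infty,0]$. By \eqref{conserved}, $L_bq=0$ for $b<-r$. So $q$ has a version which is invariant under all finite permutations of $(-\infty,-r]$.

We show that $q$ is local by Ornstein's coupling. Take two words on $[-k,0]$ that agree on $(-r,0]$, and extend them independently to the left according to the Markov chain. Observe the difference of their particle numbers at the successive times when both words end with $r_0$ zeros. This is a random walk with symmetric integrable steps, which equal $1$ with positive probability. It therefore hits zero. From then on, extend both words by the same letters. The two configurations differ by a finite permutation of $(-\infty,-r]$. Hence $\mu(q\,|\,\eta|_{[-k,0]})$ depends only on the sites in $(-r,0]$. Letting $k\to\infty$, we see that the same is true of $q$.

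Let $\delta(\eta)$ be the change in the formal sum $\sum_x\tau_xq$ when the state of the origin is changed from $0$ to $1$. This is a local function which does not depend on $\eta(0)$. By \eqref{conserved}, the formal sum is unchanged when a particle is moved from $0$ to a distant empty site $y$. Thus $\delta=\tau_y\delta$ for all large $y$, and $\delta$ is a constant. It follows that $\sum_{x=0}^k\tau_x(q-\delta n_0)$ depends only on a bounded number of sites near $0$ and $k$, and that its oscillation is bounded in $k$. By decomposition (b), $(k+1)\|q-\delta m\|^2$ is bounded. Hence $q=\delta m$.

\subsection{Proof that $\chi>0$ and $\sigma>0$}
Suppose that $\sum_bL_bG_b=h-\tau h$, where the sum is finite and $G_b,h$ are local. Put $f=\sum_b\tau_{-b}G_b$. We claim that
\begin{equation}\label{pairing}
\ip{A_0f}j=\ip{\kappa(h)}m.
\end{equation}
Indeed, $\tau_b\nabla g=\sum_xA_b\tau_xg$ for local $g$, and $\tau_bBm=\sum_xxA_b\tau_xm$ by \eqref{conserved}. Since correlations decay exponentially,
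\begin{align*}
\ip{A_0f}{\nabla g}&=-\sum_x\ip{h-\tau h}{\tau_xg}=0,\\
\ip{A_0f}{Bm}&=-\sum_xx\ip{h-\tau h}{\tau_xm}=\sum_x\ip h{\tau_xm}=\ip{\kappa(h)}m.
\end{align*}
This proves \eqref{pairing}, because $Bm-j\in\Gc$.

We now exhibit such an $h$ for which \eqref{pairing} is not zero. Its existence is closely related to Nagahata's construction of gradient rates in one dimension \cite{Nagahata}. Let $\hat\eta$ be obtained from $\eta$ by deleting the origin and closing the gap. All but finitely many terms cancel in $H(\eta)-H(\hat\eta)$, so
\[
u(\eta)=(1-\eta(0))\exp\{H(\eta)-H(\hat\eta)\}
\]
is a local function.

Let $\Lambda$ be a large interval centered at the origin. Fix the configuration outside $\Lambda$ and the number $k$ of particles inside. Deleting site $x$ is a bijection from the configurations in $\Lambda$ with $\eta(x)=0$ onto the configurations of $k$ particles on $|\Lambda|-1$ sites. For $x=0$ and $x=1$, the conditional mean of $\tau_xu$ is thus the same ratio of two canonical partition functions. So $u-\tau u$ is orthogonal to every function invariant under the exchanges inside $\Lambda$. By finite-dimensional linear algebra,
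\begin{equation}\label{pressure}
u-\tau u=\sum_bL_bG^u
\end{equation}
for some local $G^u$, where the sum runs over the windows of those exchanges.

Let $\mu_\beta$ be the Gibbs measure of $H-\beta\sum_xn_x$, and let $e^{\mathsf p(\beta)}$ be the top eigenvalue of its transfer matrix. The same bijection shows that, in a finite interval, the grand canonical mean of $u$ is the ratio of the partition functions for lengths $|\Lambda|-1$ and $|\Lambda|$. The Perron--Frobenius theorem then gives $\mu_\beta(u)=e^{-\mathsf p(\beta)}$. Differentiating at $\beta=0$, where $\mathsf p'(0)=\rho$, we find
\begin{equation}\label{nonzero}
\ip{\kappa(u)}m=\sum_x\mathrm{Cov}(u,n_x)=-\rho\,\mu(u)\ne0.
\end{equation}
Hence $m\ne0$. By \eqref{pairing} and \eqref{pressure}, also $j\ne0$. This completes the proof of Lemma \ref{lem:kawasaki}(1).

\subsection{Proof of Lemma \ref{lem:kawasaki}(2)}
This is the only place where a spectral gap is used. By the theorem of Lu and Yau \cite{LY}, Kawasaki dynamics in an interval of length $\ell$ has spectral gap at least $c\ell^{-2}$, uniformly in the boundary condition and in the number of particles. Their mixing hypothesis holds for every finite-range interaction in one dimension.

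\medskip
\emph{Step 1.} Fix $\varphi\in C_c^\infty((-1,1))$ with integral one, and a local $f_0$ with $\|A_0f_0-j\|\le\eps$. By \eqref{nonzero}, there is a number $\omega$ with $\omega\Pi\kappa(u)=Dm$. Put
\[
W_N=N^{1/2}\sum_b\varphi_b\,\tau_b\big\{\omega(u-\tau u)-L_0f_0\big\}.
\]
By a summation by parts, \eqref{gordin} and Lemma \ref{lem:BG}, the part involving $u$ is $\approx Z_N(\varphi'Dm)$. The other part equals $\Theta_N(\varphi,A_0f_0)$. So Lemma \ref{lem:key} and \eqref{dual} give, for large $N$,
\begin{equation}\label{Wsmall}
\|W_N\|_{-1}\le C\eps.
\end{equation}

For large $N$, the function $W_N$ depends only on the sites in $[-N,N]$. By \eqref{pressure}, it is orthogonal to the kernel of $L^{(N)}=\sum_{|b|\le3N}L_b$. Let $G$ be the local solution of $L^{(N)}G=W_N$ which is orthogonal to this kernel, and put $\Ec^{(N)}=\sum_{|b|\le3N}\|A_bG\|^2$. The spectral gap gives
\begin{equation}\label{gap}
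\|G\|^2\le CN^2\Ec^{(N)}.
\end{equation}

\emph{Step 2.} We cut off $G$ by an average of conditional expectations, a device used in \cite{GGM,FGW}. Let
\[
\tilde G=\frac1N\sum_{k=N}^{2N-1}R_kG.
\]
Then $\ip{W_N}{\tilde G}=\ip{W_N}G$ and $\|\tilde G\|\le\|G\|$. Moreover $A_b\tilde G=0$ for $|b|>3N$.

Suppose that window $b$ straddles an end of $[-k,k]$ for some $k\in[N,2N)$. All $k$ for which it does so form an interval $k_-<k<k_+$ of $r$ integers. The projection $K_b=R_{k_+}-R_{k_-}$ commutes with $A_b$ and with every $R_k$. For $k$ in this interval, $R_k=R_{k_-}+R_kK_b$, and therefore
\[
\|(A_bR_k-R_kA_b)G\|=\|(A_bR_k-R_kA_b)K_bG\|\le C\|K_bG\|.
\]
For all other $k$ the commutator vanishes. The increments $(R_k-R_{k-1})G$ are orthogonal, and each occurs in a bounded number of the $K_bG$. Thus $\sum_b\|K_bG\|^2\le C\|G\|^2$. Together with \eqref{gap}, this gives
\[
\Ec(\tilde G)\le2\Ec^{(N)}+CN^{-2}\|G\|^2\le C\Ec^{(N)}.
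\]
By \eqref{Wsmall} and \eqref{gap},
\[
\Ec^{(N)}=-\ip{W_N}{\tilde G}\le C\eps N(\Ec^{(N)})^{1/2}.
\]
Hence $\Ec^{(N)}\le C\eps^2N^2$.

\medskip
\emph{Step 3.} For $|b|\le3N$, put $G_b=N^{-3/2}G+N^{-1}\varphi_b\tau_bf_0$, and let $f=\sum_b\tau_{-b}G_b$. By the definitions of $G$ and $W_N$,
\[
\sum_bL_bG_b=\frac\omega N\sum_b\varphi_b\tau_b(u-\tau u),
\]
which is the coboundary of a local function. A local function differs from each of its translates by such a coboundary. Hence $L_0f=\sum_b\tau_{-b}L_bG_b=h-\tau h$ for some local $h$. For large $N$,
\[
\|A_0f-A_0f_0\|\le N^{-3/2}\big((6N+1)\Ec^{(N)}\big)^{1/2}+o(1)\le C\eps,
\]
so that $\|A_0f-j\|\le C\eps$. Finally, \eqref{pairing} applied to $L_0f=h-\tau h$ gives
\[
\Pi\kappa(h)=\chi^{-1}\ip{A_0f}j\,m=(D+O(\eps))\,m,
\]
because $\|j\|^2=\sigma$. The constants do not depend on $\eps$, and the lemma is proved.

\end{document}
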